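\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\sw}{sw}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1 :} }

\begin{document}
\title{Lifting cyclic covers of any degree with maximal wild monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Oort conjecture with maximal wild monodromy: a cyclic cover of smooth projective curves in characteristic $p$, with source of genus at least $2$, is the stable reduction of a cyclic cover in characteristic $0$ whose wild monodromy group is as large as possible. The base field can be taken tame over a cyclotomic field, and the ramification filtration can be prescribed. Over an arbitrary base field with algebraically closed residue field, absolutely unramified ones included, we show that every faithful Galois action on a stable curve with cyclic wild stabilizers comes from a smooth curve.
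\end{abstract}

\section{Introduction}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $K$ is a complete discretely valued field of characteristic $0$ with residue field $k$. A smooth, projective, geometrically connected curve $C/K$ of genus at least $2$ acquires a stable model $\mathcal{C}$ over a smallest extension $M/K$, its \textsl{monodromy extension}. This extension is Galois, and the \textsl{monodromy group} $\Gal(M/K)$ acts faithfully on the special fiber $\mathcal{C}_k$. A finite group $\Gamma$ of $K$-automorphisms of $C$ also acts faithfully on $\mathcal{C}_k$, and the two actions commute. Writing $\Aut_k(\mathcal{C}_k)^{\Gamma}$ for the centralizer of $\Gamma$, one gets
\begin{equation}\label{inj}
\Gal(M/K)\hookrightarrow \Aut_k(\mathcal{C}_k)^{\Gamma}.
\end{equation}
We say that the cover $C\to C/\Gamma$ has \textsl{maximal wild monodromy} if the image of \eqref{inj} contains a $p$-Sylow subgroup.

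Lehr and Matignon asked whether the wild monodromy can reach the bound imposed by the special fiber, and they gave examples among covers of degree $p$ of the line (\cite{LM06}, see also \cite{Leiden} Question 6.17). Chr\'etien and Matignon \cite{CM} treated the special fiber $w^p-w=t^{1+q}$, where $q$ is a power of $p$. Chr\'etien \cite{Ch} treated $w^p-w=tR(t)$ for every additive polynomial $R$. For $p=2$ he also showed that the ramification filtration of his monodromy extension is that of the point at infinity of the special fiber, and he left this comparison open for odd $p$. These results rest on explicit Kummer equations of degree $p$. For the analogous problem for abelian varieties, see \cite{SZ} and \cite{Ph}.

With no condition on the monodromy, the existence of a lifting of an arbitrary cyclic cover is the Oort conjecture. After the work of Sekiguchi, Oort and Suwa \cite{SOS} and of Green and Matignon \cite{GM}, it was proved by Obus and Wewers \cite{OW14} and Pop \cite{Po}. Recent extensions to dihedral groups are in \cite{KR} and \cite{Ha}. The general liftings obtained there are defined over an unspecified finite extension, over which they have good reduction, so their monodromy is trivial.

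Two questions arise. Does \emph{every} cyclic cover lift with maximal wild monodromy? And which actions on a stable curve occur as monodromy when the field $K$ is \emph{given in advance}? In section \ref{sec:main} we answer the first one.

\begin{thm}\label{thmA}
Let $X/k$ be a smooth, projective, connected curve of genus at least $2$, and let $\Gamma\subseteq\Aut_k(X)$ be cyclic of order $p^n\ell$ with $p\nmid\ell$. Let $G$ be a $p$-Sylow subgroup of $\Aut_k(X)^{\Gamma}$. If $K$ contains $\zeta_{p^n}$ and its absolute ramification index is large enough, there is a curve $C/K$ with an action of $\Gamma$ such that $\mathcal{C}_k\simeq X$ equivariantly and such that the image of \eqref{inj} is $G$.

If $G$ fixes a point $x$, one can also require that \eqref{inj} identify the lower ramification filtration of $M/K$ with that of $G$ at $x$.
\end{thm}

In particular a tame extension of $W(k)[1/p](\zeta_{p^n})$ suffices. An explicit bound is given in Theorem \ref{main}. For the second question we prove the following, in which both $K$ and $M$ are arbitrary.

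\begin{thm}\label{thmB}
Let $M/K$ be a finite Galois extension whose group acts faithfully on a stable curve $X/k$ of genus at least $2$. Assume that the stabilizer of each point of the normalization of $X$ acts on the component through that point by a group with cyclic $p$-Sylow subgroup. Then there is a smooth curve $C/K$ with monodromy extension $M$ and stable reduction $X$, inducing the given action.

In particular, every automorphism of every stable curve over $k$ generates the monodromy group of a smooth curve over $W(k)[1/p]$.
\end{thm}

Both theorems come from one construction. To lift an action of a group $H$ on $k[[t]]$, we write it as an affine action on a function $w=t^{-m}$ with $p\nmid m$. We express the translation terms through the conjugates $h(t)$, and we treat these conjugates as independent variables permuted by $H$. The group relations then become a cocycle identity, which is linear. Once this cocycle is lifted, the implicit function theorem recovers an action on a disc.

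\medskip
\noindent\textbf{Remarks :}
\begin{enumerate}
\item For Theorem \ref{thmA} we construct a formally smooth space of deformations of $(X,\Gamma)$ over $W(k)[\zeta_{p^n}]$ that is stable under $\Aut_k(X)^{\Gamma}$. For $n=1$, compare the Oort--Sekiguchi--Suwa component of Bertin and M\'ezard \cite{BM}. We do not use \cite{OW14} or \cite{Po}. The Oort conjecture, in its form over the ring $W(k)[\zeta_{p^n}]$ (see \cite{Ob}), is a by-product.
\item For $w^p-w=tR(t)$ and every $p$, we obtain liftings with the filtration that \cite{Ch} found for $p=2$. See the example at the end. Unlike \cite{LM06} and \cite{Ch}, we do not ask the branch points to be $K$-rational and equidistant.
\item Semilinear actions on the formal disc were studied by Obus and Wewers \cite{OW20} in connection with weak wild quotient singularities. The proof of Theorem \ref{thmB} constructs such actions, with any prescribed faithful reduction, for all groups $\Z/p^n\Z\rtimes\Z/\ell\Z$. Most non-cyclic actions of this kind have no linear lifting (see \cite{Ob}).
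\end{enumerate}

\section{Background}

\noindent\textbf{Notations.} For a finite extension $L$ of $K$, we write $L^{\circ}$ for its valuation ring, $\pi_L$ for a uniformizer and $v_L$ for the normalized valuation. Groups act on the left on functions. A \textsl{coefficient ring} is a complete noetherian local ring $A$ with residue field $k$. Group actions on $A$ are always trivial on $k$. A surjection $A\to A/I$ is \textsl{small} if $I$ is killed by the maximal ideal. Suppose that $H$ acts on $A$ and on a curve $X/k$. A \textsl{semilinear lifting} of $X$ is a flat proper $A$-curve $\cX$ with an action of $H$ compatible with the action on $A$, together with an equivariant isomorphism $\cX_k\simeq X$. We use the same term for actions on $A[[T]]$.

\medskip
1. \textit{Stable reduction and descent.} Let $M/K$ be finite Galois with group $G$, and let $G$ act faithfully on a stable curve $X/k$ of genus at least $2$.

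\begin{defi}
A smooth curve $C/K$ \textsl{realizes} this action if its monodromy extension is $M$ and there is a $G$-equivariant isomorphism $\mathcal{C}_k\simeq X$.
\end{defi}

\begin{lem}\label{descent}
Let $\cX/M^{\circ}$ be a semilinear lifting of $X$ with smooth generic fiber. Then $C:=\cX_M/G$ realizes the action. Every $M^{\circ}$-automorphism of $\cX$ commuting with $G$ descends to $C$.
\end{lem}

\begin{proof}
Galois descent gives $C_M=\cX_M$ and the last assertion. So $\cX$ is the stable model of $C_M$, and $\Gal(K^{\rm alg}/K)$ acts on its special fiber through the given faithful action of $G$. The kernel of the action on the special fiber cuts out the monodromy extension (see \cite{DM} and \cite{Ch} Theorem 2.1).
\end{proof}

2. \textit{Galois extensions of local fields.} For a Galois extension of $K$ or of $k((s))$ with group $G$ and lower filtration $(G_i)$, the exponent of the different is $d=\sum_{i\geq0}(|G_i|-1)$. By \cite{Se} III \S3 Proposition 7,
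\begin{equation}\label{trace}
\Tr_{M/K}(M^{\circ})=\pi_K^{\,r}K^{\circ},\qquad r=r_{M/K}:=\lfloor d/|G|\rfloor .
\end{equation}
Both $K$ and $k((s))$ have cohomological dimension $1$ and infinitely many cyclic extensions of degree $p$. Their maximal pro-$p$ Galois groups are therefore free of infinite rank, and every finite $p$-group is a Galois group over each of them. Composing with tame extensions, so is every finite cyclic group.

\begin{lem}\label{deligne}
Let $E/k((s))$ be Galois with group $G$ and different exponent $d$. If $v_K(p)>2d/|G|$, there is a Galois extension $M/K$ with group $G$ and with the same lower ramification filtration.
\end{lem}

\begin{proof}
Put $e=v_K(p)$, so that $K^{\circ}/\pi_K^e\simeq k[s]/s^e$. By Deligne's theorem \cite{De}, the quotients of the absolute Galois groups of $K$ and $k((s))$ by their $e$-th upper ramification subgroups are isomorphic as filtered groups. We may assume $G\neq1$. If $i$ is the last lower break of $E$, its last upper break is
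\[
-1+\frac1{|G|}\sum_{j=0}^i|G_j|<\frac{2d}{|G|}<e .
\]
So $E$ corresponds to an extension $M/K$ with the same upper filtration, and hence with the same lower filtration.
\end{proof}

3. \textit{Actions on formal discs.} Let $z$ be an automorphism of order $p$ of $k[[t]]$, and put $m=v_t(zt-t)-1$. We call $m$ the \textsl{break} of $z$. By Artin--Schreier theory $p\nmid m$, and there is $w\in k((t))$ with
\begin{equation}\label{AS}
v_t(w)=-m,\qquad zw=w+1.
\end{equation}
Moreover $v_t(zf-f)\geq v_t(f)+m$ for all $f\neq0$, with equality when $p\nmid v_t(f)$.

\begin{lem}\label{invariants}
Let $A$ be an artinian coefficient ring. Let a finite group $H$ act $A$-linearly on $A[[T]]$, preserving the ideal $(T)$ and faithfully on the reduction. Put $N_HT=\prod_{h\in H}hT$. Then
\[
A((T))^H=A((N_HT)),\qquad A[[T]]^H=A[[N_HT]].
\]
\end{lem}

\begin{proof}
For $A=k$, the element $N_HT$ is a uniformizer of the fixed field. In general take a small surjection $A\to A/I$ and use induction on the length. After subtracting a series in $N_HT$, an invariant element lies in $I\otimes_kk((T))$, where the case $A=k$ applies. The second equality follows because $N_HT$ is $T^{|H|}$ times a unit.
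\end{proof}

4. \textit{Patching.} We need a semilinear form of the local-global principle of \cite{GM} and \cite{BM}.

\begin{lem}\label{patch}
Let a finite group $H$ act faithfully on a smooth, projective, connected curve $X/k$. Let $\Sigma$ be a nonempty finite $H$-stable set of points containing every $x$ with $p\mid|H_x|$. Let $A\to A'=A/I$ be an $H$-equivariant small surjection of artinian coefficient rings, and let $\cX'/A'$ be a semilinear lifting of $X$.

For one point $x$ in each orbit of $\Sigma$, let $B_x\simeq A[[T]]$ be a semilinear lifting of the $H_x$-ring $\widehat{\cO}_{\cX',x}$. Then $\cX'$ extends to a semilinear lifting $\cX/A$ whose completed local rings at these points are the $B_x$.
\end{lem}

\begin{proof}
The curve $U=X-\Sigma$ is affine, and its stabilizers have order prime to $p$. So $\cO(U)$ contains an element of trace $1$. Hence $H^i(H,N)=0$ for $i>0$ and every $\cO(U)$-module $N$ with a compatible action of $H$.

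Lift $Q'=\cO_{\cX'}(U)$ to a smooth $A$-algebra $Q$. The action of $H$ lifts semilinearly to $Q$, because the obstruction lies in $H^2(H,\Der_k(\cO(U))\otimes I)=0$. Inducing from the stabilizers, we obtain $H$-rings $B=\prod_{x\in\Sigma}B_x$ and $\mathcal{B}=\prod_{x\in\Sigma}B_x[1/T]$. The liftings of $Q'\to\mathcal{B}/I\mathcal{B}$ to a map $Q\to\mathcal{B}$ form a torsor under $\Der_k(\cO(U),\mathcal{B}\otimes_Ak)\otimes I$. As $H^1$ vanishes, one of them is equivariant.

For an affine open $V\subset X$, define $\cO_{\cX}(V)$ as the kernel of the difference map
\[
\cO_{\operatorname{Spec}Q}(V\cap U)\times\prod_{x\in V\cap\Sigma}B_x\longrightarrow\prod_{x\in V\cap\Sigma}B_x[1/T].
\]
This map is onto modulo the maximal ideal of $A$, hence onto, and both sides are flat over $A$. So the kernel is flat and its formation commutes with base change. It defines a semilinear lifting $\cX$ of $\cX'$. The maps $\widehat{\cO}_{\cX,x}\to B_x$ are maps of flat $A$-algebras that are isomorphisms over $k$, so they are isomorphisms.
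\end{proof}

\section{Main theorem}\label{sec:main}

\noindent\textbf{Notations.} In the first two parts of the theorem, $X/k$ is a smooth, projective, connected curve of genus at least $2$, and $\Gamma\subseteq\Aut_k(X)$ is an abelian group whose point stabilizers are cyclic. We choose $n$ such that the $p$-part of each $|\Gamma_x|$ divides $p^n$. We put $\Lambda=W(k)[\zeta_{p^n}]$, we let $\varpi$ be a uniformizer of $\Lambda$, and we assume $\Lambda\subseteq K^{\circ}$. None of this is assumed in the third part.

\begin{thm}\label{main}
\begin{enumerate}
\item Let $M/K$ be finite Galois, and let $G=\Gal(M/K)$ act faithfully on $X$, commuting with $\Gamma$. If $v_K(\varpi)>2r_{M/K}$, this action is realized by a curve $C/K$ carrying an action of $\Gamma$ that reduces to the given one.
\item Let $G\subseteq\Aut_k(X)^{\Gamma}$, and let $E/k((s))$ be a Galois extension with group $G$ and different exponent $d$. If $v_K(\varpi)>2d/|G|$, then $(X,\Gamma)$ is the stable reduction of a curve with $\Gamma$-action over $K$ whose monodromy group is $G$, with the lower ramification filtration of $E/k((s))$.
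\item Let $M/K$ be any finite Galois extension, and let $G=\Gal(M/K)$ act faithfully on a stable curve $X/k$ of genus at least $2$. For a point $y$ of a component $Y$ of the normalization, let $H_y$ be the image in $\Aut_k(Y)$ of the stabilizer of $y$. If every $H_y$ has a cyclic $p$-Sylow subgroup, the action is realized by a curve over $K$.
\end{enumerate}
\end{thm}

Theorem \ref{thmA} follows from part \textit{2}. One takes for $E$ any extension with group the $p$-group $G$, and one takes $E=\operatorname{Frac}\widehat{\cO}_{X,x}$ when $G$ fixes $x$. Theorem \ref{thmB} is part \textit{3}, together with the existence of cyclic extensions of every degree.

\begin{proof}
The first two steps serve for all parts. For a finite group $H$ acting on a coefficient ring $A$, let $\cP_j$ be the homogeneous part of degree $j$ of the Laurent polynomial ring $A[\xi_h^{\pm1}:h\in H]$. Put
\[
\cP_{>i}=\prod_{j>i}\cP_j,\qquad \cP=\bigcup_i\cP_{>i}.
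\]
The group $H$ acts on the ring $\cP$ through its action on $A$ and by $g\xi_h=\xi_{gh}$. If $V=(V_h)_{h\in H}$ is a family of elements of $TA[[T]]^{\times}$ and $f\in\cP_{>i}$, the substitution $\xi_h\mapsto V_h$ gives an element $f(V)\in T^{i+1}A[[T]]$.

\step{I} \textsl{Let $m>0$ be prime to $p$. Let $u_g\in A^{\times}$ and $c_g\in\cP_{>-m}$ be such that $gw=u_gw+c_g$ defines an action of $H$ on the polynomial ring $\cP[w]$, that is,
\begin{equation}\label{cocycle}
u_{gh}=g(u_h)u_g,\qquad c_{gh}=g(u_h)c_g+g(c_h).
\end{equation}
Let $I$ be a proper $H$-stable ideal of $A$. Suppose that $H$ acts semilinearly on $(A/I)[[t]]$, preserving $(t)$, and that
\begin{equation}\label{affine}
g(t^{-m})=u_gt^{-m}+c_g\big((ht)_h\big)\qquad\text{for all }g\in H.
\end{equation}
Then the action lifts to a semilinear action on $A[[T]]$ that preserves $(T)$ and satisfies \eqref{affine} with $T$ in place of $t$.}

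\noindent Consider first any system
\begin{equation}\label{system}
V_h^{-m}=T^{-m}a_h+f_h(V)\qquad(h\in H),
\end{equation}
with $a_h\in A[[T]]^{\times}$ and $f_h=\sum_{j>-m}f_{h,j}\in\cP_{>-m}$. The unknowns are $V_h=TU_h$ with $U_h\in A[[T]]^{\times}$. The system reads
\[
U_h^{-m}=a_h+\sum_{j>-m}T^{m+j}f_{h,j}(U),
\]
and the last sum is divisible by $T$. The constant terms must satisfy $U_h(0)^{-m}=a_h(0)$. By Hensel's lemma, each solution of these equations in $k$ lifts uniquely to $A$. For $i\geq1$, let $U_{h,i}$ be the coefficient of $T^i$ in $U_h$. Comparing coefficients of $T^i$ expresses $-mU_h(0)^{-m-1}U_{h,i}$ in terms of coefficients of index less than $i$. Therefore \eqref{system} has exactly one solution for each admissible choice of the residues of the $U_h(0)$.

Apply this to the system
\begin{equation}\label{Y}
Y_h^{-m}=u_hT^{-m}+c_h(Y)\qquad(h\in H).
\end{equation}
By \eqref{affine}, the family $(ht)_h$ solves it over $A/I$. Let $Y$ be the solution over $A$ with the same residues. By uniqueness over $A/I$, the series $Y_h$ reduces to $ht$. Since $u_1=1$ and $c_1=0$, we have $Y_1=T$. Define an automorphism $\phi_g$ of $A[[T]]$ by
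\[
\phi_g\Big(\sum a_iT^i\Big)=\sum g(a_i)Y_g^i.
\]
It remains to show that $\phi_g(Y_h)=Y_{gh}$, for then $\phi_g\phi_h=\phi_{gh}$.

Fix $g$, and consider the system
\begin{equation}\label{Yg}
V_{gh}^{-m}=g(u_h)Y_g^{-m}+(gc_h)(V)\qquad(h\in H),
\end{equation}
which is of the form \eqref{system}. By \eqref{Y} and \eqref{cocycle},
\[
Y_{gh}^{-m}=g(u_h)\big(u_gT^{-m}+c_g(Y)\big)+(gc_h)(Y)=g(u_h)Y_g^{-m}+(gc_h)(Y).
\]
So $Y$ solves \eqref{Yg}. Now put $Y'_{gh}=\phi_g(Y_h)$. Then $\phi_g(f(Y))=(gf)(Y')$ for all $f\in\cP$. Applying $\phi_g$ to \eqref{Y} shows that $Y'$ also solves \eqref{Yg}. Both families reduce to $(ht)_h$ modulo $I$, so $Y'=Y$.

\step{II} \textsl{Let $G=\Gal(M/K)$ and $r=r_{M/K}$. Let $\Lambda_0\subseteq K^{\circ}$ be a discrete valuation ring finite over $W(k)$, and let $G$ act $\Lambda_0$-linearly on $\cR=\Lambda_0[[x_1,\dots,x_N]]$. Let $\varphi:\cR\to M^{\circ}$ be a local $\Lambda_0$-homomorphism that is equivariant modulo $\pi_K^j$, with $j>2r$. Then $\varphi$ is congruent modulo $\pi_K^{j-r}$ to an equivariant local $\Lambda_0$-homomorphism.}

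\noindent We combine Newton's method with the averaging familiar from the work of Tate and Sen. By \eqref{trace} there is $\theta\in\pi_K^{-r}M^{\circ}$ of trace $1$. Put
\[
\delta_g=g\varphi g^{-1}-\varphi,\qquad\delta=\sum_{g\in G}g(\theta)\delta_g,\qquad\psi=\varphi+\delta=\sum_{g\in G}g(\theta)\,g\varphi g^{-1}.
\]
The map $\psi$ is $\Lambda_0$-linear and equivariant. The values of $\delta_g$ are divisible by $\pi_K^j$, and those of $\delta$ by $\pi_K^{j-r}$. As $\varphi$ and the $\varphi+\delta_g$ are ring homomorphisms,
\[
\psi(ab)-\psi(a)\psi(b)=\sum_gg(\theta)\delta_g(a)\delta_g(b)-\delta(a)\delta(b)\in\pi_K^{2(j-r)}M^{\circ}.
\]
So $\psi$ is a local homomorphism modulo $\pi_K^{j'}$, where $j'=2(j-r)>j$. Modulo $\pi_K^{j'}$ it agrees with the homomorphism $\varphi':x_i\mapsto\psi(x_i)$. Thus $\varphi'$ is equivariant modulo $\pi_K^{j'}$ and congruent to $\varphi$ modulo $\pi_K^{j-r}$. Iterating gives a convergent sequence, whose limit has the required properties.

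\bigskip
\noindent\textit{1.} Let $\Sigma$ be the set of points $x\in X$ with $p\mid|\Gamma_x|$. For each subgroup $H$ of the form $\Gamma_x$ with $x\in\Sigma$, choose a generator $\sigma$ and a root of unity $\zeta\in\Lambda$ whose order is the $p$-part of $|H|$. These choices depend only on $H$ and not on $x$. Write $|H|=pl$, $z=\sigma^l$ and $Z=\langle z\rangle$. Then $\zeta^l$ is a primitive $p$-th root of unity.

In Steps III and IV we fix $x\in\Sigma$, and $m$ is the break of $z$ at $x$. Let $A$ be an artinian coefficient ring over $\Lambda$. A \textsl{pointed disc} over $A$ is a ring $B\simeq A[[T]]$ with an $A$-linear action of $H$ lifting $\widehat{\cO}_{X,x}$, together with an $H$-stable ideal $(T)$. We call $w$ \textsl{adapted} if
\[
w\in T^{-m}B^{\times}\qquad\text{and}\qquad\sigma w-\zeta w\text{ is fixed by }Z.
\]
Adapted elements remain adapted after base change. Over $k$, the element $w$ of \eqref{AS} is adapted, because $\sigma$ commutes with $z$. Put $a=\lfloor m/p\rfloor$. Since $p\nmid m$, Lemma \ref{invariants} gives
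\begin{equation}\label{gap}
(T^{-m}B)^Z=(N_ZT)^{-a}A[[N_ZT]]\subseteq T^{1-m}B.
\end{equation}

\step{III} \textsl{If a pointed disc $B$ over $A$ has an adapted element, then every adapted element over a quotient of $A$ lifts to an adapted element over $A$.}

\noindent Let $w$ be adapted, and let $\mathcal{W}$ be the module of all $f\in T^{-m}B$ such that $\sigma f-\zeta f$ is fixed by $Z$. We claim that
\begin{equation}\label{W}
\mathcal{W}=B^Hw+(T^{-m}B)^Z.
\end{equation}
The inclusion $\supseteq$ is clear. Suppose $A=k$ and $f\in\mathcal{W}$. Then $(z-1)f$ lies in $B$, and it is fixed by $\sigma$ since $(\sigma-1)(z-1)f=0$. The same holds for $(z-1)w$, which is a unit because $w$ has valuation $-m$. So $\alpha=(z-1)f/(z-1)w$ lies in $B^H$, and $f-\alpha w$ is fixed by $z$. This proves \eqref{W} over $k$.

In general, argue by induction on the length, with $A\to A/I$ small. By Lemma \ref{invariants} and \eqref{gap}, the modules $B^H$ and $(T^{-m}B)^Z$ map onto their analogues over $A/I$. So we may subtract from $f\in\mathcal{W}$ an element of the right side of \eqref{W} to arrange that $f\in I\otimes_kt^{-m}k[[t]]$. The case $A=k$ then applies.

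By \eqref{gap} and \eqref{W}, the adapted elements are exactly the $\alpha w+\beta$ with $\alpha\in(B^H)^{\times}$ and $\beta\in(T^{-m}B)^Z$. The same description holds over every quotient of $A$, and $\alpha$ and $\beta$ can be lifted.

\step{IV} \textsl{A pointed disc over $A/I$ with an adapted element lifts to a pointed disc over $A$ with an adapted element.}

\noindent Units have $m$-th roots, so we may choose the generator $t$ of the marked ideal so that the adapted element is $t^{-m}$. By \eqref{gap} there is a series $F\in S^{-a}A[[S]]$ such that, over $A/I$,
\[
\sigma(t^{-m})=\zeta t^{-m}+F(N_Zt).
\]
Let $H$ act trivially on $A$, and put $c=F\big(\prod_{h\in Z}\xi_h\big)$. This element is fixed by $Z$, and it lies in $\cP_{>-m}$ because $pa<m$. Extend $\sigma$ to $\cP[w]$ by $\sigma w=\zeta w+c$. Then
\[
\sigma^lw=\zeta^lw+b,\qquad b=\sum_{i=0}^{l-1}\zeta^{l-1-i}\sigma^ic,
\]
and $b$ is fixed by $z$. As $\zeta^l$ is a primitive $p$-th root of unity in $\Lambda$,
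\[
\sigma^{pl}w=\zeta^{pl}w+(1+\zeta^l+\dots+\zeta^{l(p-1)})b=w.
\]
So $H$ acts on $\cP[w]$ in the way required by Step I. Equation \eqref{affine} holds for $\sigma$. It therefore holds for all powers of $\sigma$, because the substitution $\xi_h\mapsto ht$ is equivariant. Step I gives a pointed disc over $A$ in which $\sigma(T^{-m})-\zeta T^{-m}=F(N_ZT)$. So $T^{-m}$ is adapted.

\medskip
For an artinian coefficient ring $A$ over $\Lambda$, let $\mathcal{D}(A)$ be the set of isomorphism classes of deformations $\cX/A$ of $(X,\Gamma)$ with sections through the points of $\Sigma$ that are permuted by $\Gamma$. Each $\widehat{\cO}_{\cX,x}$ with $x\in\Sigma$ is then a pointed disc. Let $\cH(A)\subseteq\mathcal{D}(A)$ be the subset where all these discs have an adapted element. This defines a subfunctor, and $\cH(k)$ is a point.

\step{V} \textsl{The functor $\cH$ is pro-represented by a ring $\cR\simeq\Lambda[[x_1,\dots,x_N]]$.}

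\noindent The marked curve $(X,\Sigma)$ has no infinitesimal automorphisms. So it has a universal deformation, and $\mathcal{D}$ is pro-represented by the fixed locus of $\Gamma$ in its base.

Let $A_1\to A_0\leftarrow A_2$ be given, with $A_2\to A_0$ onto. Take an element of $\mathcal{D}(A_1\times_{A_0}A_2)$ whose images lie in $\cH(A_1)$ and $\cH(A_2)$. Its disc at $x$ is the fiber product of the discs over $A_1$ and $A_2$. Choose an adapted element $w_1$ over $A_1$. By Step III, its image over $A_0$ lifts to an adapted element $w_2$ over $A_2$. The pair $(w_1,w_2)$ is adapted. Hence
\[
\cH(A_1\times_{A_0}A_2)=\cH(A_1)\times_{\cH(A_0)}\cH(A_2).
\]
The tangent space of $\cH$ lies in that of $\mathcal{D}$, so it has finite dimension. By Schlessinger's criterion \cite{Sc}, $\cH$ is pro-representable.

Let $A\to A/I$ be small and $\cX'\in\cH(A/I)$. At one point of each $\Gamma$-orbit in $\Sigma$, lift the pointed disc by Step IV. Apply Lemma \ref{patch} to $\Gamma$, acting trivially on $A$; if $\Sigma$ is empty, use a free orbit in its place. The marked ideals give sections, and we obtain an element of $\cH(A)$ above $\cX'$. So $\cH$ is formally smooth over $\Lambda$, and $\cR$ is a power series ring.

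\step{VI} \textsl{The action of $G$ is realized.}

\noindent An element $g\in G$ commutes with $\Gamma$. So it permutes $\Sigma$, and it does not change the stabilizer of a point or the break $m$. Since $\sigma$ and $\zeta$ depend only on the stabilizer, $g$ takes adapted elements to adapted elements. Thus the action of $G$ on $\mathcal{D}$, by change of the identification of the special fiber, preserves $\cH$.

It follows that $G$ acts $\Lambda$-linearly on $\cR$. It also acts semilinearly on the universal curve over $\cR$, lifting its action on $X$ and commuting with $\Gamma$. The group law is respected because isomorphisms between deformations are unique. The universal curve is algebraic by Grothendieck's existence theorem.

Let $\varphi:\cR\to M^{\circ}$ be given by $x_i\mapsto0$. Modulo $\varpi$ it factors through the residue field of $\cR$, so it is equivariant modulo $\varpi$. Since $v_K(\varpi)>2r_{M/K}$, Step II gives an equivariant homomorphism $\cR\to M^{\circ}$. The pullback of the universal curve, with the diagonal action of $G$, is a smooth semilinear lifting of $X$. It carries a linear action of $\Gamma$ commuting with $G$. Lemma \ref{descent} proves part \textit{1}.

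\bigskip
\noindent\textit{2.} We have $v_K(p)\geq v_K(\varpi)>2d/|G|$. Lemma \ref{deligne} gives an extension $M/K$ with group $G$ and with the filtration of $E$. Its different exponent is $d$, so $v_K(\varpi)>2r_{M/K}$ and part \textit{1} applies.

\bigskip
\noindent\textit{3.} From now on $K$ is arbitrary. The root of unity of Step IV is replaced by an element of trace zero.

\step{A} \textsl{Let $L/K$ be finite and let $H\subseteq\Aut(L/K)$ have a cyclic $p$-Sylow subgroup $P$. Every faithful action of $H$ on $k[[t]]$ lifts to a semilinear action on $L^{\circ}[[T]]$ preserving $(T)$.}

\noindent If $P=1$, choose $t$ so that $H$ acts on it by a character, and take the Teichm\"uller lift of this character. Assume now that $P=\langle\sigma\rangle\neq1$, and let $Z=\langle z\rangle$ be its subgroup of order $p$. Both $P$ and $Z$ are normal in $H$. Define $\epsilon:H\to\F_p^{\times}$ by $g^{-1}zg=z^{\epsilon(g)}$. Take $w$ as in \eqref{AS}, and choose $t$ so that $w=t^{-m}$.

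We have $z(gw)=gw+\epsilon(g)$, so $gw-\epsilon(g)w$ is fixed by $Z$. Its valuation is at least $-m$ and is divisible by $p$. It therefore lies in $V=t^{1-m}k[[t]]$. Let $H$ act on $k((t))$ by $g*f=\epsilon(g)^{-1}gf$. Then
\[
b_g=g*w-w
\]
is a $1$-cocycle of $H$ with values in $(V,*)$.

There is $\beta\in L^{\times}$ such that
\begin{equation}\label{beta}
\sum_{h\in Z}h\beta=0,\qquad g\beta/\beta\equiv\epsilon(g)^{-1}\pmod{\pi_L}\quad\text{for all }g\in H.
\end{equation}
Indeed, $z\pi_L-\pi_L$ has the first property, and so does its product with any power of a uniformizer $\pi$ of $L^P$. The residue of $g\pi/\pi$ is a faithful character of the cyclic group $H/P$. Its powers give all characters $H\to k^{\times}$, so a suitable power of $\pi$ gives the second property.

Form $\cP$ for $A=L^{\circ}$, and let $\mathcal{N}=\beta\cP_{>-m}\subset\cP\otimes_AL$. This is an $H$-module. By \eqref{beta}, the map
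\[
e:\mathcal{N}\to(V,*),\qquad\beta f\mapsto\bar f\big((ht)_h\big),
\]
is equivariant. It is onto, as one sees by using series in $\xi_1$ alone. We claim that $b$ lifts to a cocycle with values in $\mathcal{N}$.

The element $b_\sigma$ of $V$ is fixed by $Z$. So $b_\sigma=\bar F(N_Zt)$ for some $F\in S^{-a}L^{\circ}[[S]]$, where $a=\lfloor m/p\rfloor$. Put $c=F\big(\prod_{h\in Z}\xi_h\big)\in\cP_{>-m}$. As $c$ is fixed by $Z$,
\[
\sum_{h\in Z}h(\beta c)=c\sum_{h\in Z}h\beta=0.
\]
Hence $\beta c$ is killed by $\sum_{h\in P}h$. Since $P$ is cyclic, $\beta c$ is the value at $\sigma$ of a cocycle $P\to\mathcal{N}$, and this cocycle lifts $b|_P$. Taking corestrictions, we see that $[H:P]$ times the class of $b$ lies in the image of $H^1(H,\mathcal{N})$. The index is prime to $p$, so the class of $b$ itself lies in the image. As $e$ is onto, we can correct by a coboundary. This gives a cocycle $\tilde b:H\to\mathcal{N}$ with $e(\tilde b_g)=b_g$ for all $g$, as claimed.

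Put
\[
u_g=\beta/g\beta\in(L^{\circ})^{\times},\qquad c_g=\tilde b_g/g\beta\in\cP_{>-m}.
\]
The identity $\tilde b_{gh}=\tilde b_g+g\tilde b_h$ gives \eqref{cocycle}. Modulo $\pi_L$,
\[
u_gw+c_g\big((ht)_h\big)=\epsilon(g)(w+b_g)=gw,
\]
which is \eqref{affine}. Step I now gives the lifting.

\step{B} \textsl{The stable curve $X$ has a semilinear lifting over $M^{\circ}$, possibly with singular generic fiber.}

\noindent Let $Y$ be a component of the normalization of $X$. Let $G_Y$ be its stabilizer, and let $G'_Y$ be the kernel of $G_Y\to\Aut_k(Y)$. The group $H=G_Y/G'_Y$ acts faithfully both on $Y$ and on $L=M^{G'_Y}$, and its point stabilizers are the groups $H_y$. Choose a nonempty finite $H$-stable set $\Sigma\subset Y$ containing the points above nodes and the points with nontrivial stabilizer.

At one point $y$ of each orbit in $\Sigma$, lift the action of $H_y$ by Step A. Apply Lemma \ref{patch} successively over the rings $L^{\circ}/\pi_L^i$, and algebraize. We obtain a smooth semilinear lifting of $Y$ over $L^{\circ}$. The ideals $(T)$ give disjoint sections through the points of $\Sigma$, and $H$ permutes these sections.

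Extend scalars to $M^{\circ}$ and induce from $G_Y$ to $G$. Doing this for one component in each orbit gives a semilinear lifting of the normalization of $X$. It has sections through the points above the nodes, permuted by $G$. Glue these sections in pairs according to the nodes of $X$. The gluing is a pushout and commutes with base change (\cite{Kn} \S3), so $G$ acts on the result. This is the required lifting.

\step{C} \textsl{There is a semilinear lifting with smooth generic fiber.}

\noindent Let $\cR=W(k)[[x_1,\dots,x_N]]$ be the universal deformation ring of $X$. We may choose the coordinates so that the universal curve is smooth where $x_1\cdots x_N\neq0$ (\cite{DM} \S1). The group $G$ acts on $\cR$ and on the universal curve. Semilinear liftings over $M^{\circ}$ correspond to equivariant local $W(k)$-homomorphisms $\cR\to M^{\circ}$. Let $\varphi_0$ be the homomorphism given by Step B.

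The continuous $W(k)$-derivations $\partial:\cR\to M^{\circ}$ at $\varphi_0$ form a free $M^{\circ}$-module, with coordinates $\partial x_i$. The group $G$ acts semilinearly on it by $\partial\mapsto g\partial g^{-1}$. By Galois descent, the invariant derivations span it after tensoring with $M$. As $K$ is infinite, there is an invariant $\partial$ with $\partial x_i\neq0$ for all $i$.

For $j$ large, define $\varphi_j$ by $x_i\mapsto\varphi_0(x_i)+\pi_K^j\partial x_i$. It is congruent to $\varphi_0+\pi_K^j\partial$ modulo $\pi_K^{2j}$, so it is equivariant modulo $\pi_K^{2j}$. Step II gives an equivariant $\varphi$ with
\[
\varphi(x_i)\equiv\varphi_0(x_i)+\pi_K^j\partial x_i\pmod{\pi_K^{2j-r}},\qquad r=r_{M/K}.
\]
For $j$ large enough, all the $\varphi(x_i)$ are nonzero. The corresponding lifting has smooth generic fiber, and Lemma \ref{descent} proves part \textit{3}.
\end{proof}

\noindent\textbf{Example :} Let $X$ be the curve $w^p-w=tR(t)$, where $R$ is additive of degree $q>2$, and let $\Gamma$ be generated by $w\mapsto w+1$. The genus of $X$ is $q(p-1)/2$. The $p$-Sylow subgroup $G$ of $\Aut_k(X)^{\Gamma}$ is extra-special of order $pq^2$, with center $\Gamma$. Its filtration at infinity is (see \cite{LM05} and \cite{Ch} \S1)
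\[
G=G_0=G_1\supsetneq\Gamma=G_2=\dots=G_{1+q}\supsetneq\{1\}.
\]
So $d=2(pq^2-1)+q(p-1)$, and $2d/|G|<5$. By part \textit{2} of Theorem \ref{main}, the cover has a lifting $C/K$ with maximal wild monodromy and with exactly this filtration whenever $v_K(\zeta_p-1)\geq5$. For $q\geq4$ this includes the field obtained by adjoining $(\zeta_p-1)^{1/(1+q)}$ to $W(k)[1/p]$, which is the base used in \cite{Ch}.

Since $X/\Gamma$ has genus $0$, the group $\Gamma$ fixes no nonzero vector in the prime-to-$p$ Tate modules of $\Jac(C)$. The Swan conductor and the conductor exponent are therefore
\begin{align*}
\sw(\Jac(C)/K)&=q(p-1)\sum_{i=1}^{1+q}\frac{|G_i|}{|G|}=(p-1)(q+1),\\
f(\Jac(C)/K)&=(p-1)(2q+1).
\end{align*}
For $p=2$ this is the value $2q+1$ found in \cite{Ch}.

\medskip
\noindent\textbf{Remarks :}
\begin{enumerate}
\item The hypothesis of part \textit{3} is local, so $G$ may be far from cyclic. For instance, suppose that every component of the normalization of $X$ is a projective line with three points above nodes. Then every $H_y$ is a subgroup of $\mathfrak{S}_3$. So a full $p$-Sylow subgroup of $\Aut_k(X)$ is a monodromy group over every $K$, and every extension of $K$ with that group is a monodromy extension.
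\item We do not know whether part \textit{3} holds with no hypothesis on the groups $H_y$. Cyclicity is used only in Step A, to lift the cocycle $b$. Steps B and C reduce the general question to the existence of pointed semilinear liftings of the local actions.
\end{enumerate}

\end{document}
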